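\documentclass[a4paper]{amsart}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{dfn}{Definition}
\newtheorem*{que}{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sign}{sign}

\title{The elliptic genus in positive curvature and symmetry rank five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a closed, positively curved Spin manifold of any dimension has constant elliptic genus if its isometry group has rank at least five. More generally, an oriented, positively curved $4k$--manifold with this symmetry is rationally cobordant to a linear combination of $\CP^{2k}$ and $\HP^k$. For the latter statement, five is optimal. The proof recovers the local data of the torus action from the fixed point sets of subgroups of codimension at most two, including the disconnected ones.
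\end{abstract}

\maketitle

\section{Introduction}

What can the characteristic numbers of a manifold of positive sectional curvature be? The classical examples leave little room, since in high dimensions they are spheres and projective spaces. Yet very few restrictions have been proved.

For Spin manifolds, the basic one is the vanishing of the $\hat{A}$--genus, due to Lichnerowicz \cite{Lic63}. It uses only the scalar curvature. A natural source of finer obstructions is the elliptic genus
$$ \phi_0(M^{4k}) = q^{-k/2} \, \hat{A}\Big(M, \bigotimes_{j \text{ odd}} \Lambda_{-q^j} T_{\C}M \otimes \bigotimes_{j \text{ even}} S_{q^j} T_{\C}M\Big), \qquad j \geq 1,
$$
whose coefficients are indices of twisted Dirac operators. It is constant for homogeneous Spin manifolds \cite{HS90}, and Dessai asked the following \cite[Question 20]{Des07}.

\begin{que}
Does every closed Spin manifold of positive sectional curvature have constant elliptic genus?
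\end{que}

In dimension $n$, this asks for the vanishing of the first $\lceil n/8 \rceil$ coefficients. The evidence so far is measured by the \emph{symmetry rank}, the rank of the isometry group. Dessai \cite{Des05, Des07} proved that symmetry rank $2r$ forces $r+1$ coefficients to vanish if $n$ is large compared to $r$. Weisskopf \cite{Wei17} showed that in symmetry rank $s$ either $M$ is rationally $4$--periodic or the first $\min\{\lfloor n/16 \rfloor + 1, 2^{s-3}\}$ coefficients vanish; see also Amann and Kennard \cite{AK14}. Constancy follows from Wilking's classification \cite{Wil03} in symmetry rank $n/4+1$, and it holds in symmetry rank $n/4$ for $n = 12, 16$ \cite{AK15}. In these results, the rank has to grow with the number of coefficients that one wants to control.

We show that a fixed rank controls all of them. Below, \emph{positively curved} always refers to the sectional curvature.

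\begin{thm} \label{thmA}
Let $M$ be a closed, connected, positively curved Spin manifold of symmetry rank at least five. Then the elliptic genus $\phi_0(M)$ is constant and equal to the signature of $M$.
\end{thm}

In particular, the rationally $4$--periodic manifolds left aside in \cite{Wei17} are no exception. Theorem \ref{thmA} comes from a statement about all Pontryagin numbers, which needs no Spin structure.

\begin{thm} \label{thmB}
Let $M^{4k}$ be a closed, connected, oriented, positively curved manifold of symmetry rank at least five. Then there are $\lambda_{\C}, \lambda_{\HH} \in \Q$ with
$$ [M] = \lambda_{\C} \, [\CP^{2k}] + \lambda_{\HH} \, [\HP^k] \quad \text{in} \quad \Omega^{\mathrm{SO}}_{4k} \otimes \Q.
$$
If $M$ is Spin, then $\lambda_{\C} = 0$.
\end{thm}

\begin{cor} \label{corB}
If, in Theorem \ref{thmB}, the class $p_1(M)$ vanishes rationally, then all Pontryagin numbers of $M$ vanish.
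\end{cor}

The corollary applies when $b_4(M) = 0$, where \cite{Wei17} obtains the vanishing of the elliptic genus from a logarithmic symmetry rank. It also gives the vanishing of the Witten genus predicted by Stolz \cite{Sto96} for String manifolds in this class. The Cayley plane has symmetry rank four, $b_4 = 0$ and signature one. So the number five is optimal in Theorem \ref{thmB} and Corollary \ref{corB}. The same example shows that it is optimal in our last result.

\begin{thm} \label{thmC}
Let $M^n$ be a closed, connected, oriented, positively curved manifold of even dimension and symmetry rank at least five. If the odd Betti numbers of $M$ vanish, then there is an isomorphism from the rational cohomology ring of $S^n$, $\CP^{n/2}$ or $\HP^{n/4}$ to that of $M$ which preserves the Pontryagin classes.
\end{thm}

Here the cohomology ring was determined in rank seven by Kennard, Wiemeler and Wilking \cite{KWW21} and in rank six by Nienhaus \cite{Nie22}. Standard Pontryagin classes were obtained by Goertsches and Wiemeler \cite{GW15} for $\mathrm{GKM}_3$ actions, and by Dessai and Wilking \cite{DW04} for homotopy complex projective spaces with a torus action of rank linear in the dimension. Dessai's question itself remains open, and we prove nothing about it in symmetry rank at most four.

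Let us outline the argument and its sources. Curvature serves to show that the fixed point components of all subgroups of codimension at most two in $T^5$ are rational spheres or projective spaces. This follows from \cite{KWW21}, \cite{Nie22} and the recent work of Nienhaus and Wulle \cite{NW26}, up to one exceptional cohomology ring, which we rule out.

The rest is topology. We compare each connected component of the one-skeleton of the action with a linear action. This strategy is taken from \cite{GW15}, \cite{KWW21} and \cite{Nie22}, and goes back to Hsiang and Su \cite{HSu75}. The use of real incidence geometry in rank five also appears in \cite{Nie22}. In \cite{KWW21} and \cite{Nie22}, the odd Betti numbers are assumed to vanish, and the weights are needed only up to scalar factors. For characteristic numbers this is not enough, because actions on projective spaces can have exotic weights \cite{Pet72}. Our main new step is Lemma \ref{key}, which uses the disconnected subgroups to find the weights exactly. We then identify the characteristic classes along the fixed point set and apply the fixed point formula. No information on the cohomology of $M$ is required.

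Section 2 collects the tools, Section 3 determines the weights, and Section 4 contains the proofs of the theorems.

\section{Geometric and topological tools}

Manifolds are closed and smooth, and they are connected unless they arise as fixed point sets. Cohomology has rational coefficients.

\subsection{Totally geodesic submanifolds}
We use the theorems of Frankel \cite{Fra61} and Wilking \cite[Theorem 2.1]{Wil03} in the following form.

\begin{thm} \label{conn}
Let $Y_1, Y_2$ be totally geodesic submanifolds of codimensions $k_1 \geq k_2$ in a positively curved manifold $Z^n$.
\begin{enumerate}[1.)]
\item The inclusion $Y_1 \hookrightarrow Z$ is $(n-2k_1+1)$--connected.
\item If $k_1 + k_2 \leq n$, then $Y_1 \cap Y_2$ is non-empty and $Y_1 \cap Y_2 \hookrightarrow Y_1$ is $(n-k_1-k_2)$--connected.
\end{enumerate}
\end{thm}

An isometric torus action on an oriented, positively curved manifold of even dimension has a fixed point \cite{Ber66}. The fixed point components of any closed subgroup are totally geodesic, of even codimension and orientable \cite[Theorem 1.8]{KWW21}.

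\begin{dfn}
An orientable manifold is \emph{standard} if it has the rational cohomology ring of a point, an even-dimensional sphere, or a complex or quaternionic projective space. It is \emph{exceptional} if it has the rational cohomology ring of $S^2 \times \HP^m$ with $m \geq 1$.
\end{dfn}

\begin{thm} \label{fix}
Let $F$ be a fixed point component of an effective isometric $T^d$--action on an oriented, positively curved manifold of even dimension.
\begin{enumerate}[1.)]
\item If $d = 5$ \cite[Theorem A]{KWW21} or $d = 4$ \cite[Theorem A]{Nie22}, then $F$ is standard.
\item If $d = 3$, then $F$ is standard or exceptional \cite[Theorem B]{NW26}.
\end{enumerate}
\end{thm}

The next result is needed only for Theorem \ref{thmC}.

\begin{thm}[{\cite[Theorem C]{Nie22}}] \label{recog}
Let $T^d$, $d \geq 5$, act effectively on an oriented manifold $M$ of even dimension with vanishing odd Betti numbers. If all fixed point components of all subtori of codimension two are standard, then so is $M$.
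\end{thm}

\subsection{Elliptic genus}
The genera $\phi_0$, $\hat{A}$ and $\sign$ are linear on $\Omega^{\mathrm{SO}}_* \otimes \Q$. Beyond this, we need only the values
\begin{equation} \label{values}
\phi_0(\HP^k) = \sign(\HP^k), \qquad \hat{A}(\HP^k) = 0, \qquad \hat{A}(\CP^{2k}) = (-16)^{-k} \tbinom{2k}{k} \neq 0
\end{equation}
for $k \geq 1$; see \cite{HS90} and \cite{HBJ92}.

\subsection{Localization} \label{locsec}
Let a torus $T$ act effectively on an oriented manifold $M$ of even dimension $n > 0$. Let $\Lambda$ be its character group, $V = \Lambda \otimes \Q = H^2(BT)$ and $R = H^*(BT) = \Sym V$. \emph{Lines} and \emph{planes} are linear subspaces of $V$. In a polynomial expression, a line stands for one of its generators. A congruence modulo a subspace $U$ refers, for elements of $R$, to the ideal generated by $U$.

A \emph{vertex} is a component $F$ of $M^T$. Its normal bundle is a sum of complex bundles $E_\alpha$ on which $T$ acts by $\alpha \in \Lambda \setminus \{0\}$, with one $\alpha$ chosen from each pair $\pm\alpha$. These $\alpha$, counted with multiplicity and up to sign, are the \emph{weights} at $F$. They span $V$.

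For a subgroup $L \subset \Lambda$, let $M_L$ be the fixed point set of $\bigcap_{\alpha \in L} \ker \alpha$. For a subspace $U \subset V$, put $M_U = M_{U \cap \Lambda}$. The component $M_L(F)$ of $M_L$ containing $F$ is called a \emph{piece}. Its weights at $F$ are the weights of $M$ that lie in $L$. The dimension of their span is the \emph{rank} of the piece, and it is the dimension of the quotient of $T$ that acts effectively on it. Since $M_L \cap M_{L'} = M_{L \cap L'}$, a piece of a piece is a piece of $M$.

Let $N$ be an oriented piece. For $u \in H_T^*(N)$, let $u_F \in R$ be the value of $u$ at a point of $F$. If $F$ and $F'$ lie in one component of $N_U$, then $u_F \equiv u_{F'}$ modulo $U$. We have $\chi(N) = \sum_{F \subset N} \chi(F)$. For a subtorus $K$, the restriction $H_K^*(N) \to H_K^*(N^K)$ becomes an isomorphism over the fraction field of $H^*(BK)$. Finally,
\begin{equation} \label{abbv}
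\int_N u = \sum_{F \subset N} I^N_F(u|_F), \qquad \text{where} \quad I_F^N(v) = \int_F \frac{v}{e_T(\nu^N_F)}
\end{equation}
and $\nu_F^N$ is the normal bundle of $F$ in $N$. For these facts, see \cite{Hsi75} and \cite{AB84}.

Suppose that $N$ is standard and not a point. Then $H^*(N) = \Q[g]/(g^{\chi(N)})$. We write $\deg g = 2\mu(N)$, so that
\begin{equation} \label{dim}
\dim N = 2\mu(N)(\chi(N) - 1), \qquad \text{and} \quad \mu(N) \leq 2 \ \text{ if } \ \chi(N) \geq 3.
\end{equation}
A \emph{generator} of $N$ is a lift of $g$ to $H_T^*(N)$, again called $g$. It is unique up to scaling and adding an element of $R$. By localization,
\begin{equation} \label{ring}
H_T^*(N) = R[g] \Big/ \prod_{F \subset N} (g - g_F)^{\chi(F)},
\end{equation}
the values $g_F$ are distinct, and $g|_F$ generates the algebra $H^*(F) \otimes \operatorname{Frac} R$.

\section{Combinatorics of the weights}

No curvature is involved in this section. We keep the notation of \S\ref{locsec} and assume throughout that all pieces of rank at most one are standard.

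\subsection{Weights joining two marks}
To treat vertices of all dimensions alike, we attach $\chi(F)$ formal \emph{marks} to each vertex $F$. A mark $p$ lies in a piece if its vertex does, and $M_L(p)$ and $u_p$ refer to its vertex. A piece $N$ thus contains $\chi(N)$ marks.

For marks $p \neq q$ and a cyclic subgroup $L \subset \Lambda$, possibly zero, let $\mu_L(p,q) = \mu(M_L(p))$ if $q$ lies in $M_L(p)$, and $\mu_L(p,q) = 0$ otherwise. For an arbitrary subgroup $L$ and a subspace $U$, define
\begin{equation} \label{add}
\mu_L = \mu_0 + \sum_{\ell} (\mu_{L \cap \ell} - \mu_0), \qquad \mu_U = \mu_{U \cap \Lambda},
\end{equation}
where $\ell$ runs over all lines. The identity
\begin{equation} \label{count}
\sum_{q \neq p} \mu_L(p,q) = \tfrac12 \dim M_L(p)
\end{equation}
holds for cyclic $L$ by \eqref{dim}, and then for all $L$ by counting weights line by line.

Let $p \neq q$ be marks in a standard piece $N$ with generator $g$. If their vertices differ, put $e^N_{pq} = g_p - g_q$. If they have the same vertex $F$, expand $g|_F$ in powers of a generator $\xi$ of the ring $H^*(F)$, and let $e_{pq}^N \in R$ be the coefficient of $\xi$. In both cases, $e^N_{pq}$ is a non-zero polynomial of degree $\mu(N) - \mu_0(p,q)$, defined up to a rational factor.

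\begin{lem} \label{pair}
\begin{enumerate}[1.)]
\item If $L' \subset L$, then $\mu_{L'}(p,q) \leq \mu_L(p,q)$.
\item Let $N = M_L(p)$ be standard. If $q$ is not in $N$, then $\mu_L(p,q) = 0$. If $q \neq p$ is in $N$, then $\mu_L(p,q) = \mu(N)$ and, up to a rational factor,
$$ e^N_{pq} = \prod_\ell \ell^{\,\mu_{L \cap \ell}(p,q) - \mu_0(p,q)}.
$$
In particular, any two vertices of $N$ lie in a common piece of rank one in $N$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $X \subset N$ be standard pieces containing $p$ and $q$, with generators $h$ and $g$. Since $g|_X$ is a polynomial in $h$ over $R$, the element $e^X_{pq}$ divides $e^N_{pq}$. Comparing degrees gives 1.) for cyclic groups, and \eqref{add} gives it in general.

For $X = M_{L \cap \ell}(p)$, we can pull $h$ back from the quotient of $T$ acting effectively on $X$. Then $e^X_{pq}$ is a rational multiple of a power of $\ell$. Hence the product in 2.) divides $e^N_{pq}$, and $\mu_L(p,q) \leq \mu(N)$ for $q$ in $N$. For the other marks, $\mu_L(p,q) = 0$ by definition. By \eqref{dim} and \eqref{count}, both sides of the inequality have the same sum over $q$. So equality holds for every $q$.
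\end{proof}

We have $\mu_{\Z\alpha}(p,q) = \mu_0(p,q)$ unless $\alpha$ divides a weight at $p$. M\"obius inversion on each line therefore gives a unique function $W(p,q) \colon \Lambda/{\pm 1} \to \Z$ of finite support whose sum over $L/{\pm 1}$ is $\mu_L(p,q)$ for every $L$. A priori, it may take negative values. If it does not, we regard it as a multiset of vectors up to sign.

The \emph{lines of the pair} $(p,q)$ are the lines $\ell$ with $\mu_\ell(p,q) > \mu_0(p,q)$. Their span is denoted by $U(p,q)$. Since the weights at $p$ span $V$, \eqref{count} implies
\begin{equation} \label{span}
\sum_{q \neq p} U(p,q) = V.
\end{equation}

\subsection{Triples of marks}
For the rest of this section, we assume that $\dim T \geq 5$ and that all pieces of rank at most two are standard.

\begin{lem} \label{ultra}
Let $p, q, r$ be distinct marks, and consider the three numbers $\mu_L(p,q)$, $\mu_L(p,r)$ and $\mu_L(q,r)$.
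\begin{enumerate}[1.)]
\item If one of them is positive, then the other two are equal.
\item If $L$ has rank at most two and two of them are positive, then all three are equal and at most $2$.
\end{enumerate}
\end{lem}

\begin{proof}
For $L$ of rank at most two, both claims follow from Lemma \ref{pair} and \eqref{dim}. For general $L$ with $\mu_L(p,q) > 0$, choose a line $\ell$ with $\mu_{L \cap \ell}(p,q) > 0$. By \eqref{add},
$$ \mu_L = \mu_{L \cap \ell} + \sum_{P} (\mu_{L \cap P} - \mu_{L \cap \ell}),
$$
where $P$ runs over the planes containing $\ell$. Each term takes the same value on $(p,r)$ and on $(q,r)$.
\end{proof}

Hence the relation ``$p = q$ or $\mu_\Lambda(p,q) > 0$'' divides the marks into \emph{classes}. These correspond to the components of the one-skeleton that contain fixed points. On the pairs in a class $\Gamma$, the number $\mu_\Lambda(p,q)$ has a constant value $\mu$, and $n = 2\mu(|\Gamma| - 1)$ by \eqref{count}. In particular, $|\Gamma| \geq 2$.

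\begin{dfn}
A triple $(p,q,r)$ of distinct marks in one class is \emph{free} if $U(p,r) \not\subset U(p,q)$.
\end{dfn}

The following lemma is the central step of the paper.

\begin{lem} \label{key}
Suppose that the class $\Gamma$ contains a free triple. Then $\mu \leq 2$, every pair in $\Gamma$ extends to a free triple, and all $W(p,q)$ are multisets. For each free triple $(p,q,r)$, there are $x, y \in U(p,q)$ and $z \in V \setminus U(p,q)$ such that
\begin{align*}
W(p,q) &= \{x - y\}, & W(p,r) &= \{z - x\}, & W(q,r) &= \{z - y\} && \text{if } \mu = 1,\\
W(p,q) &= \{x \pm y\}, & W(p,r) &= \{z \pm x\}, & W(q,r) &= \{z \pm y\} && \text{if } \mu = 2.
\end{align*}
\end{lem}

\begin{proof}
Fix a free triple. Write $A_L = \mu_L(p,q)$, $B_L = \mu_L(p,r)$, $C_L = \mu_L(q,r)$, $U = U(p,q)$ and $\Lambda_0 = U \cap \Lambda$. Then $A_{\Lambda_0} = \mu > B_{\Lambda_0}$, so Lemma \ref{ultra} forces $B_{\Lambda_0} = C_{\Lambda_0} = 0$.

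Let $D$ be the set of $v \in \Lambda$ with $B_{\Z v} > 0$ or $C_{\Z v} > 0$. It is finite, non-empty and disjoint from $U$. Take $v \in D$ and put $L_0 = \Lambda_0 + \Z v$. Since $A_{L_0} = \mu$, Lemma \ref{ultra} gives $B_{L_0} = C_{L_0} = \mu$. By \eqref{add} and monotonicity, this means
$$ B_{L_0 \cap \ell} = B_\ell \quad \text{and} \quad C_{L_0 \cap \ell} = C_\ell \quad \text{for every line } \ell.
$$
In particular, the image of $D$ in $V/U$ spans a line. We choose $v \in D$ whose image has the largest absolute value.

If $B_\ell > 0$, the generators of $L_0 \cap \ell$ lie in $D$. By the choice of $v$, one of them lies in $v + \Lambda_0$, and none of its proper multiples lies in $D$. Listing this generator $B_\ell$ times for each $\ell$, we obtain $\beta_1, \ldots, \beta_\mu \in v + \Lambda_0$. In the same way, $C$ yields $\gamma_1, \ldots, \gamma_\mu \in v + \Lambda_0$. By construction,
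\begin{equation} \label{layer}
B_L = \#\{i \mid \beta_i \in L\} \quad \text{and} \quad C_L = \#\{j \mid \gamma_j \in L\} \quad \text{for all } L \subset L_0.
\end{equation}
Let $L' \subset \Lambda_0$ and $L = L' + \Z\beta_i$. Then $B_L > 0$, and so
$$ A_{L'} = A_L = C_L = \#\{j \mid \gamma_j - \beta_i \in L'\}.
$$
This shows that
\begin{equation} \label{transport}
W(p,q) = \{\gamma_1 - \beta_i, \ldots, \gamma_\mu - \beta_i\} \quad \text{for every } i.
\end{equation}

Let $\bar\beta$ and $\bar\gamma$ be the means of the two lists. By \eqref{transport}, the quadratic form
$$ \sum_j (\gamma_j - \beta_i)^2 = \sum_j (\gamma_j - \bar\gamma)^2 + \mu\,(\beta_i - \bar\gamma)^2 \in \Sym^2 V
$$
does not depend on $i$. So the $\beta_i$ take at most two values, and if they take two, the midpoint of these is $\bar\gamma$. The same holds with the lists exchanged. If one list has no repeated entry, we conclude that $\mu \leq 2$, with $\bar\beta = \bar\gamma$ in the case $\mu = 2$.

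Suppose instead that $\beta$ is repeated in the first list and $\gamma$ in the second. If $\beta \neq \gamma$, they are linearly independent, and Lemma \ref{ultra} gives $A_L = B_L = C_L = 2$ for $L = \Z\beta + \Z\gamma$. Let $g$ be a generator of $M_L(p)$. By Lemma \ref{pair}, the differences $g_p - g_r$, $g_q - g_r$ and $g_p - g_q$ are non-zero multiples of $\beta^2$, $\gamma^2$ and $(\gamma - \beta)^2$. This is impossible, because these squares are linearly independent. Thus $\beta = \gamma$. Lemma \ref{ultra} now gives $B_L \leq 2$ for $L = \Z\beta + \Z\beta_i$ and all $i$. So $\mu = 2$, and again $\bar\beta = \bar\gamma$.

Since $\mu \leq 2$, the span of any pair in $\Gamma$ has dimension at most two. By \eqref{span}, every pair extends to a free triple, and by \eqref{transport} all the functions $W$ are multisets. Then \eqref{layer} gives $W(p,r) = \{\beta_i\}$ and $W(q,r) = \{\gamma_j\}$. For $\mu = 1$, take $z = \beta_1$, $x = 0$ and $y = \beta_1 - \gamma_1$. For $\mu = 2$, take $z = \bar\beta$, $x = \beta_1 - z$ and $y = \gamma_1 - z$.
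\end{proof}

To find a free triple, we use two facts about finite sets in a real projective space. By the Sylvester--Gallai theorem, a set that is not collinear has a projective line containing exactly two of its points. The second fact is due to Edelstein and Kelly \cite[Theorem 3]{EK66}.

\begin{thm} \label{EK}
Let three finite, non-empty, pairwise disjoint subsets of a real projective space be given. If every projective line meeting two of them meets the third, then their union lies in a projective subspace of dimension at most three.
\end{thm}

\begin{lem} \label{exist}
Every class with at least three marks contains a free triple.
\end{lem}

\begin{proof}
Otherwise \eqref{span} gives $U(p,q) = V$ for all pairs in the class $\Gamma$.

\smallskip
\textit{Case 1: two marks $p, p' \in \Gamma$ have the same vertex.} Let $q \in \Gamma$ be a third mark. Since $\mu_0(p,p') > 0$, Lemma \ref{ultra} shows that
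$$ \mu_L(p,q) > 0 \quad \Longrightarrow \quad \mu_L(p,q) = \mu_L(p,p') \leq 2
$$
for $L$ of rank at most two. We apply this to the planes spanned by two lines of $(p,q)$. It follows that $\mu_0(p,q) = 0$, that $\mu_\ell(p,q) = 1$ for each line $\ell$ of $(p,q)$, and that no three of these lines are coplanar. Hence $\mu_0(p,p') = 1$, and the two pairs have no line in common. Moreover, a plane through two lines of $(p,q)$ contains a line of $(p,p')$, and a plane through one line of each pair contains a second line of $(p,q)$.

Fix a line $\ell_0$ of $(p,q)$. The other lines of $(p,q)$ define distinct points of $\mathbb{P}(V/\ell_0)$, which are not collinear. By the Sylvester--Gallai theorem, two of them, $\ell_1$ and $\ell_2$, are such that $\ell_0 + \ell_1 + \ell_2$ contains no fourth line of $(p,q)$. But $\ell_1 + \ell_2$ contains a line $\delta$ of $(p,p')$, and then $\ell_0 + \delta$ contains a fourth line of $(p,q)$, a contradiction.

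\smallskip
\textit{Case 2: all vertices of $\Gamma$ are points.} Take three marks. By Lemma \ref{ultra}, a line $\ell$ of two of the three pairs is a line of all three, with the same value of $\mu_\ell$. Let $\mathcal{Z}$ be the set of these common lines, and let $\mathcal{A}, \mathcal{B}, \mathcal{C}$ be the sets of the remaining lines of the three pairs. They are disjoint, and they are all empty or all non-empty, since $\mu$ is the same for the three pairs.

Suppose that they are non-empty. If a plane contains lines from two of the sets $\mathcal{A}, \mathcal{B}, \mathcal{C}, \mathcal{Z}$, then it contains lines from each of $\mathcal{A}, \mathcal{B}, \mathcal{C}$, by Lemma \ref{ultra} and \eqref{add}. Theorem \ref{EK} shows that $\mathcal{A} \cup \mathcal{B} \cup \mathcal{C}$ spans a subspace of $V$ of dimension at most four. A line of $\mathcal{Z}$ is coplanar with a line of $\mathcal{A}$ and a line of $\mathcal{B}$, so it lies in this subspace as well. This contradicts $U(p,q) = V$.

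Hence all pairs in $\Gamma$ have the same lines. Take two of them, $\ell_1$ and $\ell_2$, and let $N = M_{\ell_1 + \ell_2}(p)$. The marks of $N$ are those of $\Gamma$, and $\mu(N) = 2$. By Lemma \ref{pair}, a suitable generator has values $g_p = t_p \ell_1 \ell_2$ with distinct $t_p \in \Q$.

The weights of $N$ lie on $\ell_1$ and $\ell_2$. The piece $N_{\ell_2}(p)$ contains all vertices of $N$. The value of its equivariant normal Euler class at a vertex is, up to sign, the product of the weights on $\ell_1$. This value is constant modulo $\ell_2$, hence constant. The same holds with $\ell_1$ and $\ell_2$ exchanged. So the product of all weights of $N$ is the same at each vertex, up to sign. The integral of $\prod_{q \neq p}(g - g_q)$ over $N$ does not depend on $p$. By \eqref{abbv}, neither does $\prod_{q \neq p} |t_p - t_q|$. But as $|\Gamma| \geq 3$, this product is strictly larger for the smallest $t_p$ than for the second smallest.
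\end{proof}

\subsection{Linear models}
It remains to fit the triples together.

\begin{prop} \label{linear}
Let $\Gamma$ be a class with at least three marks. There are vectors $a_p \in V$, $p \in \Gamma$, such that either $W(p,q) = \{a_p - a_q\}$ for all pairs in $\Gamma$, or $W(p,q) = \{a_p + a_q, a_p - a_q\}$ for all pairs in $\Gamma$.
\end{prop}

\begin{proof}
By Lemma \ref{exist}, we may use Lemma \ref{key}.

Let $\mu = 1$, and write $W(p,q) = \{w_{pq}\}$. Let $S \subset \Gamma$ have two, three or four elements, let $o \in S$, and let $U$ be spanned by the $w_{op}$ with $p \in S \setminus \{o\}$. By Lemma \ref{ultra}, $U$ contains $w_{pq}$ for all $p \neq q$ in $S$. As $\dim U \leq 3$, there is a mark $s$ with $w_{os} \notin U$. The triples $(o,p,s)$ are free, so we can choose signs with $w_{ps} \equiv w_{os}$ modulo $U$ for all $p \in S$. Then the triples $(p,q,s)$ are free as well, and $w_{pq} = \pm(w_{ps} - w_{qs})$, because $w_{ps} + w_{qs} \notin U$. This proves the claim for $S$.

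Now fix $o, o'$ with $w = w_{oo'} \neq 0$. On $S = \{o, o', p, q\}$, normalize the solution by $a_o = 0$ and $a_{o'} = w$. Then $2wa_p = w^2 + w_{op}^2 - w_{o'p}^2$ in $R$. So $a_p$ does not depend on $q$, and these solutions define one on $\Gamma$.

Let $\mu = 2$. Writing $W(p,q) = \{x \pm y\}$ defines a multiset $H(p,q) = \{x,y\}$ in $V/{\pm 1}$, which spans $U(p,q)$. For a free triple, Lemma \ref{key} says that
\begin{equation} \label{H}
H(p,q) = \{x,y\}, \quad H(p,r) = \{x,z\}, \quad H(q,r) = \{y,z\}, \quad z \notin U(p,q).
\end{equation}
Fix $p$ and a free triple $(p,q_1,q_2)$. Let $a_p$ be the unique common element of $H(p,q_1)$ and $H(p,q_2)$, and let $U = U(p,q_1) + U(p,q_2)$, so that $\dim U \leq 3$. If $U(p,q) \not\subset U$, then $H(p,q)$ has one element outside $U$ and meets both $H(p,q_i)$. So it contains $a_p$. By \eqref{span}, there is at least one such mark $q_3$. If $U(p,q) \subset U$, then $H(p,q)$ meets $H(p,q_3)$, necessarily in $a_p$. Thus $a_p \in H(p,q)$ for all $q$. In \eqref{H}, this forces $a_p = x$ and $a_q = y$.
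\end{proof}

In the first case, $T$ acts on $\hat{M} = \CP^{|\Gamma|-1}$ by diagonal matrices with weights $a_p$, where we translate so that one $a_p$ is zero. In the second case, $2a_p$ and $a_p - a_q$ lie in $\Lambda$. The diagonal matrices with weights $a_p$ are then defined up to a common sign, and $T$ acts on $\hat{M} = \HP^{|\Gamma|-1}$. We call $\hat{M}$ the \emph{model} of $\Gamma$. It has dimension $n$.

The marks of $\hat{M}$ correspond to the coordinate axes, hence to $\Gamma$, and $\hat{M}$ has the same functions $\mu_L(p,q)$ as $M$. By Lemma \ref{pair} and \eqref{count}, a standard piece $N = M_L(p)$ with $p \in \Gamma$ and the piece $\hat{N} = \hat{M}_L(p)$ have the same marks, the same value of $\mu$ and the same weights. In particular, each vertex $F$ of $\Gamma$ corresponds to a vertex $\hat{F}$.

\section{Proofs of the results}

\subsection{Characteristic classes}
We first complete the topological part.

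\begin{thm} \label{top}
Let a torus of dimension at least five act effectively on an oriented manifold $M^n$ of even dimension. Suppose that all pieces of rank at most two are standard.
\begin{enumerate}[1.)]
\item If $n = 4k$, then $[M]$ is a rational linear combination of $[\CP^{2k}]$ and $[\HP^k]$.
\item If $M$ is standard, then some isomorphism from the cohomology ring of $S^n$, $\CP^{n/2}$ or $\HP^{n/4}$ to $H^*(M)$ preserves the Pontryagin classes.
\end{enumerate}
\end{thm}

\begin{proof}
In Steps 1 to 5, we fix a class $\Gamma$ with $|\Gamma| \geq 3$ and consider only vertices and pieces whose marks belong to $\Gamma$.

\smallskip
\textit{Step 1. For a standard piece $N$ of rank at least two, there is an isomorphism of graded $R$--algebras $\theta_N \colon H_T^*(\hat{N}) \to H_T^*(N)$ that preserves the values at the vertices.}

The piece $\hat{N}$ has a generator $\hat{g}$ with values $a_p$, for suitable signs, if $\mu(N) = 1$, and with values $a_p^2$ if $\mu(N) = 2$. Since the rank is at least two, there are at least two vertices. If there are more, the values of $\hat{g}$ do not lie on an affine line. For $\mu(N) = 2$, this holds because the affine line through the squares of two independent vectors contains no third square.

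Let $g$ be a generator of $N$. By Lemma \ref{pair}, $g_F - g_{F'} = c_{FF'}(\hat{g}_{F} - \hat{g}_{F'})$ with $c_{FF'} \in \Q \setminus \{0\}$. For three vertices whose values $\hat{g}_F$ are not collinear, the three constants agree. For three collinear ones, they agree by comparison with a fourth vertex off the line. So all constants agree, and we can normalize $g$ to have the same values as $\hat{g}$. By \eqref{ring}, $\hat{g} \mapsto g$ defines $\theta_N$.

\smallskip
\textit{Step 2. For each vertex $F$, there is a graded ring isomorphism $H^*(\hat{F}) \to H^*(F)$ whose $R$--linear extension $\theta_F$ satisfies $\theta_N(u)|_F = \theta_F(u|_{\hat{F}})$ for all $N \supset F$ as in Step 1.}

We may assume that $F$ has two marks $p, p'$. Let $\ell_F = U(p,p')$. This is zero or the line $\Q a_p$. Fix a generator $\hat\xi$ of $H^*(\hat{F})$. Call a piece $X \supset F$ of rank one \emph{admissible} if its weights do not lie in $\ell_F$. Then $\mu(X) = \mu(F)$, so by \eqref{dim} it contains a second vertex $F'$. Let $\hat{h}$ be the generator of $\hat{X}$ that restricts to $\hat\xi$ on $\hat{F}$. By Lemma \ref{pair}, $X$ has a generator $h$ with $h_F = 0$ and $h_{F'} = \hat{h}_{F'}$. Put $\xi_X = h|_F$, a generator of $H^*(F)$.

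Let $N \supset X$ be as in Step 1, and write $\hat{g}|_{\hat{X}} = P(\hat{h})$ with a polynomial $P$ over $R$. The class $g|_X - P(h)$ has the value zero at $F$ and at $F'$. If $\mu(N) = \mu(X)$, it is a polynomial of degree at most one in $h$, so it vanishes. Otherwise $\mu(N) = 2$ and $\mu(X) = 1$, and it equals $\varepsilon h(h - h_{F'})$ with $\varepsilon \in \Q$. By Lemma \ref{pair}, the coefficients of $\xi_X$ in $g|_F$ and in $P(\xi_X)$ both lie in $\ell_F$, whereas $h_{F'} \notin \ell_F$. Hence $\varepsilon = 0$. In both cases,
$$ g|_F = P(\xi_X) \quad \text{and} \quad \hat{g}|_{\hat{F}} = P(\hat\xi).
$$
Any two admissible pieces lie in a common piece $N$ of rank two. The linear coefficient of $P$ is $e^{\hat{N}}_{pp'} \neq 0$, so $\xi_X$ does not depend on $X$. Every $N \supset F$ as in Step 1 contains an admissible piece. Therefore $\hat\xi \mapsto \xi_X$ defines $\theta_F$.

\smallskip
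\textit{Step 3. The map $\theta_F$ takes the Chern classes of $\hat{E}_\alpha$ to those of $E_\alpha$.}

Let $N = M_L(F)$ have rank two. The integrals over $N$ and $\hat{N}$ vanish on the powers of the generator below the top one, and they are non-zero rational numbers on the top one. So $\int_N \circ\, \theta_N = c_N \int_{\hat{N}}$ with $c_N \in \Q \setminus \{0\}$. We apply this over $\operatorname{Frac} R$ to classes supported on $\hat{F}$. By \eqref{abbv},
\begin{equation} \label{local}
I^N_F \circ \theta_F = c_N \, I^{\hat{N}}_{\hat{F}}.
\end{equation}
By Poincar\'e duality on $F$, the class $e_T(\nu_F^N)$ is a rational multiple of $\theta_F\, e_T(\nu_{\hat{F}}^{\hat{N}})$. Divide both classes by their values at a point and take logarithms. With $s_j$ the $j$th power sum of the Chern roots, we obtain
\begin{equation} \label{poles}
\sum_{\alpha \in L} \delta_j(\alpha)\, \alpha^{-j} = 0, \qquad \text{where} \quad \delta_j(\alpha) = s_j(E_\alpha) - \theta_F\, s_j(\hat{E}_\alpha) \in H^{2j}(F).
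\end{equation}
The sum runs over the distinct weights at $F$ in $L$. Suppose that $\delta_j(\alpha) \neq 0$, and choose $\alpha$ so that no proper multiple has this property. Take $L = \Z\alpha + \Z\beta$ for a weight $\beta$ independent of $\alpha$. Then exactly one term of \eqref{poles} has a pole along $\alpha = 0$, a contradiction.

\smallskip
\textit{Step 4. The map $\theta_F$ takes the Pontryagin classes of $\hat{F}$ to those of $F$.}

Let $\dim F > 0$. Two weights at $F$ that are independent modulo $\ell_F$ define a piece $N$ of rank two with $\mu(N) = \mu(F)$. Let $\pi_j$ be the additive characteristic class of degree $4j$ given by the $j$th power sum of the Pontryagin roots, and let $0 < 4j \leq \dim F$. By Step 3, the equivariant class $\Delta = \pi_j(TN) - \theta_N\, \pi_j(T\hat{N})$ restricts on $F$ to
$$ \pi_j(TF) - \theta_F\, \pi_j(T\hat{F}) = \kappa\, (g|_F - g_F)^i, \qquad \kappa \in \Q, \quad i = 2j/\mu(F).
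$$
Since $i < \chi(F)$, the restriction $H_T^{4j}(N) \to H_T^{4j}(F)$ is injective. Thus $\Delta = \kappa(g - g_F)^i$. At any other vertex of $N$, the value of $\Delta$ is zero, because $N$ and $\hat{N}$ have the same weights. Hence $\kappa = 0$.

\smallskip
\textit{Step 5. There is $c_\Gamma \in \Q$ with $I^M_F \circ \theta_F = c_\Gamma\, I^{\hat{M}}_{\hat{F}}$ for all vertices $F$ of $\Gamma$.}

Any two vertices of $\Gamma$ lie in a common piece $N = M_U(F)$ of rank two, where $U$ is a plane. Let $e$ and $\hat{e}$ be the equivariant Euler classes of the normal bundles of $N$ in $M$ and of $\hat{N}$ in $\hat{M}$. By Step 3, $e|_F = \varepsilon_F\, \theta_F(\hat{e}|_{\hat{F}})$ with $\varepsilon_F = \pm 1$ for each vertex $F \subset N$. Modulo $U$, the values $e_F$ are non-zero and independent of $F$, and so are the values $\hat{e}_F$. Hence $\varepsilon_F$ is independent of $F \subset N$. By \eqref{local}, the claimed identity holds with the constant $\varepsilon_F c_N$ for all vertices of $N$, and so with one constant for all vertices of $\Gamma$.

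\smallskip
\textit{Step 6. A class with two marks contributes zero to \eqref{abbv} for every polynomial in the equivariant Pontryagin classes of $M$.}

Suppose that the marks are two isolated fixed points $p$ and $q$. By \eqref{count}, they have the same weights. Let $\ell$ be the line of a weight and $X = M_\ell(p)$. From $\int_X 1 = 0$, we see that the equivariant Euler class of $TX$ has opposite values at $p$ and $q$. The values of the Euler class of its normal bundle agree up to sign, and they are congruent and non-zero modulo $\ell$. So they are equal, and the two contributions cancel.

Otherwise both marks belong to one vertex $F$, a rational sphere of dimension $2j > 0$. It is the only vertex of each piece $N = M_L(F)$ of rank two. Hence $I_F^N(1) = \int_N 1 = 0$, which is the equation in \eqref{poles} with $\delta_j(\alpha) = s_j(E_\alpha)$. As in Step 3, all $s_j(E_\alpha)$ vanish. The rational Pontryagin classes of $F$ vanish by the signature theorem. So the integrand on $F$ lies in $\operatorname{Frac} R$ and has integral zero.

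\smallskip
\textit{Conclusion.} By Steps 3 and 4, $\theta_F$ takes the restrictions of the equivariant Pontryagin classes of $\hat{M}$ to those of $M$. By \eqref{abbv} and Steps 5 and 6, each Pontryagin number of $M$ is the sum, over the classes $\Gamma$ with $|\Gamma| \geq 3$, of $c_\Gamma$ times the same Pontryagin number of the model of $\Gamma$. This proves 1.).

For 2.), the case of a rational sphere follows from the signature theorem. Otherwise $\chi(M) \geq 3$, and all marks form one class by Lemma \ref{pair}. Steps 1 and 2 apply to $N = M$. Since $H_T^*(M)$ injects into $H_T^*(M^T)$, the map $\theta_M$ preserves the equivariant Pontryagin classes. Reducing modulo $V$ gives the claim.
\end{proof}

\subsection{Pieces of rank two}
We now return to curvature. In this subsection, $T = T^5$ acts effectively and isometrically on an oriented, positively curved manifold $M$ of even dimension.

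Let $N = M_L(F)$ be a piece of rank $r \leq 2$, where $L$ is generated by its weights, and let $U = L \otimes \Q$. Choose $5 - r$ weights at $F$ that form a basis of $V/U$, and let $L'$ be generated by them and $L$. Then $L' \cap U = L$. So $N$ is a fixed point component of the $(5-r)$--torus annihilating $U$, acting on
\begin{equation} \label{Mprime}
M' = M_{L'}(F),
\end{equation}
and this action has finite kernel. By Theorem \ref{fix}, pieces of rank at most one are standard, and pieces of rank two are standard or exceptional. In particular, Lemma \ref{pair} is available. We will exclude the exceptional pieces, using repeatedly the following observation.

\smallskip
$(\ast)$ A standard manifold with a non-zero class of degree two and square zero is a $2$--sphere.
\smallskip

Let $X$ be an exceptional piece of rank two and dimension $4m+2$, whose weights span the plane $U_X$. Lift generators of $H^2(X)$ and $H^4(X)$ to equivariant classes $c$ and $y$. Then $H_T^*(X)$ is free over $R$ with basis $y^i, cy^i$, $0 \leq i \leq m$. After adding an element of $V$ to $c$, we have $c^2 \in R$. So $c^2 = w^2$, where $\pm w \in V$ are the values of $c$. We call a vertex \emph{northern} if $c$ has the value $w$ there.

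\begin{lem} \label{exc}
\begin{enumerate}[1.)]
\item We have $w \neq 0$. Each component of $X_{\Q w}$ is a $2$--sphere on which $c$ is non-zero in ordinary cohomology. It has two fixed points, exactly one of which is northern.
\item Let $u \neq v$ be northern vertices. Then $y_u \not\equiv y_v$ modulo $w$, and $b_u - b_v \in \Sym^2 U_X$ for every $b \in H_T^4(X)$. Moreover, $u$ and $v$ lie in a common piece of rank one in $X$.
\end{enumerate}
\end{lem}

\begin{proof}
\textit{Ad 1.}: Let $K$ be the subtorus annihilating $w$, and let $\mathcal{K}$ be the fraction field of $H^*(BK)$. The localization of $H_K^*(X)$ is free over the local ring $\mathcal{K}[c]/(c^2)$. So is its direct summand $H^*(\Sigma) \otimes \mathcal{K}$, for each component $\Sigma$ of $X^K$. Hence $c$ restricts to a non-zero class of square zero in $H^2(\Sigma)$. As $\Sigma$ is a piece of rank at most one, it is a $2$--sphere by $(\ast)$.

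If $w = 0$, then $\Sigma$ is a vertex, and a piece of rank one in $X$ containing it contradicts $(\ast)$. So $w \neq 0$. If $T$ fixed $\Sigma$, then $c|_\Sigma = \pm w + \xi$ with $\xi \neq 0$, contradicting $c^2 = w^2$. So $\Sigma$ has two fixed points, and $c$ has different values at them because $\int_\Sigma c \neq 0$.

\textit{Ad 2.}: The classes $c$ and $y$ generate $H_K^*(X)$, and $c$ has the value zero modulo $w$ everywhere. By localization, the values of $y$ modulo $w$ separate the components of $X^K$. For the second claim, note that $H_T^4(X) = \Q y \oplus Vc \oplus \Sym^2 V$, and that $y$ may be pulled back from the quotient of $T$ acting effectively on $X$.

Finally, consider $(c + w)\prod_{v'} (y - y_{v'})$, where $v'$ runs over the $m$ northern vertices other than $u$. This class has degree $\dim X$ and a non-zero value only at $u$. By \eqref{abbv}, that value is a rational multiple of the product of the weights of $X$ at $u$. So $y_u - y_v$ is divisible by some line $\ell$. Modulo $\ell$, both $c$ and $y$ have the same values at $u$ and $v$. By localization, $u$ and $v$ lie in one component of $X_\ell$.
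\end{proof}

\begin{prop} \label{planes}
All pieces of $M$ of rank at most two are standard.
\end{prop}

\begin{proof}
Suppose that $N$ is an exceptional piece of rank two, with classes $c, y$ and the vector $w \in U = U_N$ as above. Let $p$ be a northern vertex, and let $M'$ be as in \eqref{Mprime}. The construction of $Y$ below, and the use of the first Pontryagin class in Claim 2, follow Nienhaus and Wulle \cite{NW26}.

We apply the Sylvester--Gallai theorem to the weights of $M'$ at $p$ in $\mathbb{P}(V/U)$. It gives distinct three-dimensional subspaces $U_1, U_2 \supset U$, each containing such a weight outside $U$, with the property that all such weights in $U_1 + U_2$ lie in $U_1 \cup U_2$. Put
$$ Y = M'_{U_1}(p), \qquad Y' = M'_{U_2}(p), \qquad Z = M'_{U_1 + U_2}(p),
$$
numbered so that $\dim Y \leq \dim Y'$. Then $\dim Y + \dim Y' = \dim Z + \dim N$. By Theorem \ref{conn}, $Y \cap Y' = N$, and $N \hookrightarrow Y$ is $(\dim N)$--connected. As $\dim N \geq 6$, the restriction $H_T^i(Y) \to H_T^i(N)$ is an isomorphism for $i \leq 4$. So $c$ and $y$ extend to $Y$, with
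\begin{equation} \label{H4}
c^2 = w^2 \quad \text{and} \quad H_T^4(Y) = \Q y \oplus Vc \oplus \Sym^2 V.
\end{equation}
Call a vertex $u$ of $Y$ \emph{regular} if it is a point, $c_u = w$, and $Y_{\Q w}(u)$ is a $2$--sphere on which $c$ is non-zero in ordinary cohomology. By Lemma \ref{exc}, $p$ is regular. A bar will denote reduction modulo $w$.

\smallskip
\textit{Claim 1. Let $u$ be regular, let $\ell \neq \Q w$ be a line, and let $v \neq u$ be a vertex of $Y_\ell(u)$. Then $v$ is regular and $\bar{y}_u - \bar{y}_v \in \Q\bar\ell^2$.}

The piece $Y_{\ell + \Q w}(u)$ has rank two, and on it $c$ is non-zero with square zero in ordinary cohomology. By $(\ast)$, it is exceptional. Since $c_v \equiv c_u$ modulo $\ell$, the vertex $v$ is northern. Now Lemma \ref{exc} gives the claim.

\smallskip
\textit{Claim 2. If $v \neq p$ is regular, then $\bar{y}_v \neq \bar{y}_p$.}

Suppose that $\bar{y}_v = \bar{y}_p$, and let $\nu$ be the normal bundle of $Y$ in $Z$. By \eqref{H4}, the equivariant class $p_1(\nu)$ has the same value modulo $w$ at $v$ and at $p$. Its value at a fixed point is the sum of the squares of the weights of $\nu$. At $p$, these weights lie in $U_2$, which contains $w$. So at $v$ the sum of squares vanishes modulo $U_2$, and all weights of $\nu$ at $v$ lie in $U_2$. Hence
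$$ \dim Z_{U_2}(v) + \dim Y' \geq \dim Z - \dim Y + \dim Y' \geq \dim Z.
$$
By Theorem \ref{conn}, these two components of $Z_{U_2}$ meet, so they coincide. Thus $v \in Y \cap Y' = N$, contradicting Lemma \ref{exc}.

\smallskip
Choose weights $\beta \in U \setminus \Q w$ and $\gamma \in U_1 \setminus U$ of $Y$ at $p$. They span a plane $P$ with $w \notin P$. Let $X = Y_P(p)$. For each line $\ell$ containing a weight of $X$ at $p$, the standard piece $X_\ell(p)$ contains a vertex $v_\ell \neq p$. For two such lines $\ell \neq \ell'$, the two claims give
$$ \bar{y}_{v_\ell} - \bar{y}_{v_{\ell'}} = \kappa \bar\ell^2 - \kappa' \bar\ell'^2 \quad \text{with} \quad \kappa\kappa' \neq 0.
$$
This is not a multiple of a square. So $v_\ell \neq v_{\ell'}$, and by Claim 1 these vertices lie in no common piece of rank one in $X$.

By Lemma \ref{pair}, $X$ is not standard. So it is exceptional, with its own class $c'$ and vector $w' = c'_p$. For $\ell \neq \Q w'$, the vertex $v_\ell$ is northern in $X$. By Lemma \ref{exc}, there can be only one such line $\ell$, and then $X_\ell(p)$ has codimension two in $X$. By Theorem \ref{conn}, its inclusion into $X$ is $3$--connected. So $c'$ restricts to a non-zero class of square zero on the standard piece $X_\ell(p)$, which has dimension at least four. This contradicts $(\ast)$.
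\end{proof}

\subsection{Proofs of Theorems \ref{thmA}, \ref{thmB} and \ref{thmC}}
In each case, we fix a five-dimensional torus in the isometry group of $M$.

\begin{proof}[Proof of Theorem \ref{thmB}]
By Proposition \ref{planes}, Theorem \ref{top} applies and gives the expression for $[M]$. If $M$ is Spin, then $\hat{A}(M) = 0$ by \cite{Lic63}, and \eqref{values} shows that $\lambda_{\C} = 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
If the dimension is not divisible by four, both genera vanish. Otherwise Theorem \ref{thmB} and \eqref{values} give
$$ \phi_0(M) = \lambda_{\HH}\, \phi_0(\HP^k) = \lambda_{\HH} \sign(\HP^k) = \sign(M). \qedhere
$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
The five-torus has a fixed point, so $4k \geq 10$ and $k \geq 3$. Hence the characteristic numbers $p_1^k$ and $p_1^{k-2}(p_1^2 - 2p_2)$ vanish on $M$. On $\CP^{2k}$, they are $(2k+1)^k$ and $(2k+1)^{k-1}$. On a suitably oriented $\HP^k$, they are $(2k-2)^k$ and $(2k-2)^{k-2}(2k-14)$. The determinant of these values is
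$$ -18(k+1)(2k+1)^{k-1}(2k-2)^{k-2} \neq 0.
$$
Therefore $\lambda_{\C} = \lambda_{\HH} = 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
A fixed point component of a subtorus of codimension two contains a fixed point of the whole torus. So it is a piece of rank at most two, and it is standard by Proposition \ref{planes}. By Theorem \ref{recog}, $M$ is standard. The second part of Theorem \ref{top} completes the proof.
\end{proof}

\end{document}
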